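\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Hsm}{\mathrm{Hilb}^{\mathrm{sm}}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\AAut}{\mathbf{Aut}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newenvironment{dem}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

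\begin{document}

\title[Realisation of algebraic stacks as moduli]{Realisation of algebraic stacks as moduli of smooth polarised varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be an algebraic stack of finite type over $\Z$. We prove that $\X$ is isomorphic to a union of connected components of the moduli stack of smooth polarised varieties, if and only if it is the quotient of a quasi-affine scheme by some $\GL_n$. The varieties can be taken to be iterated blow-ups of products of projective spaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

Let $\M$ be the moduli stack of smooth polarised varieties, over $\Z$. Its stabilisers are linear algebraic groups. Florence \cite{Fl} proved that they obey no further constraint: over any field, every linear algebraic group is the automorphism group scheme of a smooth projective variety. That theorem describes $\M$ at a single point. The corresponding global problem is the following.

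\begin{qu}\label{Qu}
Which algebraic stacks occur as connected components of $\M$?
\end{qu}

Several partial answers are known. By Vakil's ``Murphy's law'' \cite{Va}, every singularity of finite type over $\Z$ appears on the moduli of smooth surfaces, up to smooth factors. The first manifolds whose deformation space is a non-reduced point are due to Bauer and Pignatelli \cite{BP}. Koll\'ar \cite{Ko2} realised every smooth toric variety, and many algebraic spaces, as a moduli space for a suitable class of smooth polarised varieties. Bragg and Lieblich \cite{BL} showed that every Deligne--Mumford gerbe over a field is a residual gerbe of the stack of curves. They asked for a natural moduli stack containing all gerbes with affine stabilisers. For automorphism groups that are not linear, see \cite{BS}.

This paper gives a complete answer to Question \ref{Qu} for stacks of finite type, in all characteristics at once. The theory of Hilbert schemes shows that such a component is a quotient $[U/\GL_n]$, with $U$ quasi-affine. Theorem \ref{Main} says that every such quotient occurs. Thus the stabilisers, the singularities and the global geometry of a component can be prescribed together, and exactly. For instance, every quasi-projective scheme over $\Z$ is a fine moduli space, for a class of smooth polarised varieties that is closed under deformation and under smooth specialisation. The question of Bragg and Lieblich is answered by $\M$.

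As in \cite{Fl} and \cite{Ko2}, the varieties are blow-ups, whose centres encode linear algebra. Here one must also control all their deformations, and all their smooth limits. The Theorem is stated in Section \ref{SecThm} and proved in Section \ref{SecProof}. Sections \ref{SecConv} to \ref{SecSpec} contain the tools. Two of them may be useful elsewhere.
\begin{enumerate}
\item Every stack $[U/\GL_n]$ as above is a moduli stack of smooth subvarieties in a product of projective spaces, subject to inclusions and disjointness conditions (Proposition \ref{PropUniv}). This is a global, stack-theoretic relative of Mn\"ev's theorem \cite{Mn}.
\item Wi\'sniewski's invariance of nef values \cite{W1,W2} holds in positive and mixed characteristic (Proposition \ref{PropNef}). The use of the hard Lefschetz theorem is his idea. We apply it to the square of the variety, which makes the contraction theorem unnecessary.
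\end{enumerate}

\section{Statement of the Theorem.}\label{SecThm}

An object of $\M$ over a scheme $S$ is a smooth proper algebraic space $X\to S$ with geometrically connected fibres, together with a class $\lambda\in\Pic_{X/S}(S)$ that is ample on geometric fibres. A stack is \emph{basic} if it is isomorphic to $[U/\GL_n]$, for a quasi-affine scheme $U$. By theorems of Totaro \cite{To} and Gross \cite[Theorem A]{Gr}, a noetherian algebraic stack is basic if and only if it has affine stabilisers and the resolution property (every coherent sheaf is a quotient of a vector bundle).

\begin{thm}\label{Main}
For an algebraic stack $\X$ of finite type over $\Z$, the following are equivalent.
\begin{enumerate}
\item $\X$ is basic.
\item $\X$ is isomorphic to an open and closed substack of $\M$.
\item $\X$ is isomorphic to a locally closed substack of $\M$.
\end{enumerate}
Moreover, in $(2)$ the universal variety $X\to\X$ can be chosen as follows.
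\begin{itemize}
\item[(a)] Its geometric fibres are obtained from a product of projective spaces by two blow-ups, along smooth (disconnected) centres.
\item[(b)] For $x,x'\in\X(S)$, every $S$-isomorphism $X_x\to X_{x'}$ respects polarisations. The polarisation of a geometric fibre extends uniquely to each of its infinitesimal deformations.
\end{itemize}
\end{thm}

By (b), $\X$ also computes the automorphisms and the deformations of the underlying unpolarised varieties.

\begin{coro}\label{CorQ}
Up to isomorphism, the connected components of $\M\times\overline\Q$ are exactly the connected basic stacks of finite type over $\overline\Q$.
\end{coro}

\begin{coro}\label{CorRing}
Every quasi-projective scheme over $\Z$ is open and closed in $\M$. If $B$ is a finitely generated ring and $\mathfrak m\subset B$ is a maximal ideal, then $\widehat B_{\mathfrak m}$ is the universal deformation ring of a smooth projective variety over $B/\mathfrak m$, with trivial automorphism group scheme.
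\end{coro}

\begin{coro}\label{CorGroup}
\begin{enumerate}
\item Let $R$ be a field or a Dedekind ring. Every flat affine $R$-group scheme of finite type is isomorphic to $\AAut(X/R)$, for a smooth projective $R$-scheme $X$ with geometrically connected fibres.
\item Every gerbe of finite type over a field $F$, with affine stabilisers, is a residual gerbe of $\M\times F$.
\end{enumerate}
\end{coro}

\begin{rem}
Over a field, item (1) is due to Florence, who obtains the more precise form of a single blow-up of projective space. In Theorem \ref{Main}, the dimension of the varieties depends on $\X$. Closedness refers to the chosen polarisation: nothing is claimed about limits on which it ceases to be ample.
\end{rem}

\section{Conventions, notation.}\label{SecConv}

Algebraic stacks are quasi-separated. A \emph{family} is a smooth proper morphism with geometrically connected (non-empty) fibres. A \emph{subfamily} is a closed subspace which is a family. We write $\Hsm(Y/S)$ for the open part of the Hilbert scheme that parametrises subfamilies. Two subfamilies of the same relative dimension are equal as soon as one contains the other. For a vector bundle $A$, $\P(A)$ parametrises lines in $A$.

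\subsection{Traits.}
A \emph{trait} is the spectrum of a complete discrete valuation ring $R$ with algebraically closed residue field. Its fraction field is $K$. The fibres of an $R$-scheme $X$ are $X_\eta$ and $X_0$. If $X$ is a family, then $\Pic(X)=\Pic(X_\eta)$, and every closed point of $X_0$ lifts to $X(R)$.

We use two standard criteria, for a morphism $\X\to\mathcal Y$ of algebraic stacks locally of finite type over $\Z$.
\begin{itemize}
\item[(O)] Assume that, for each Artinian local ring $A$ with algebraically closed residue field, $\X(A)\to\mathcal Y(A)$ is fully faithful, and that its essential image contains every object whose closed fibre comes from $\X$. Then the morphism is a smooth monomorphism, that is, an open immersion.
\item[(C)] An open substack is closed if, whenever it contains the generic point of a trait mapping to $\mathcal Y$, it contains the closed point. One may replace $K$ by a finite extension to check this.
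\end{itemize}

\subsection{The necessary condition.}
We need a theorem of Thomason (\cite{Th}, see \cite[Theorem 2.1]{To}). Let $G$ be a flat affine group scheme of finite type over a field or a Dedekind ring, acting on a noetherian scheme $H$ with an equivariant ample line bundle. Then $[H/G]$ has the resolution property.

\begin{lem}\label{LemNec}
The stack $\M$ is algebraic and locally of finite type over $\Z$. Its quasi-compact locally closed substacks are basic.
\end{lem}

\begin{dem}
Let $\M_m\subset\M$ be the open substack where $m\lambda$ and $(m+1)\lambda$ are very ample, without higher cohomology, on geometric fibres. Fix the Hilbert polynomial. Projective frames of the two linear systems embed $X$ in some $\P^r\times\P^s$, and one recovers $\lambda$ as $\O(-1,1)$. The subschemes obtained are characterised by open conditions, and by the closed condition $\O(m+1,-m)=0\in\Pic_{X/S}(S)$. Hence $\M_m$ is a disjoint union of stacks $[H/\PGL_{r+1}\times\PGL_{s+1}]$, with $H$ locally closed in a projective piece of $\Hilb(\P^r\times\P^s)$. A power of the Pl\"ucker bundle is equivariant and ample. By Serre's theorems, each quasi-compact substack of $\M$ lies in some $\M_m$. Apply the theorems of Thomason and Gross.
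\end{dem}

\section{Deformations of blow-ups and of products.}

In this section, $A$ is an Artinian local ring with algebraically closed residue field. The first Lemma is well known: see \cite{Ho}, \cite[Proposition 2.2]{LS}, and \cite[Section 5]{Fl} for automorphisms.

\begin{lem}\label{LemBl}
Let $Z_0\subset Q_0$ be smooth and projective over the residue field, with all components of $Z_0$ of codimension $\geq2$. Blowing up is an equivalence, from the groupoid of deformations of the pair $(Q_0,Z_0)$ over $A$, to that of deformations of $X_0:=\Bl_{Z_0}Q_0$.
\end{lem}

\begin{dem}
Set $\Theta:=\Ker(T_{Q_0}\to N_{Z_0/Q_0})$. Along a small extension, automorphisms, lifts and obstructions are governed by $H^0,H^1,H^2$ of $\Theta$ for the pair, and of $T_{X_0}$ for the blow-up. These descriptions are compatible with the natural arrow $\Theta\to\beta_*T_{X_0}$, where $\beta:X_0\to Q_0$. The cokernel of $T_{X_0}\to\beta^*T_{Q_0}$ is the tautological quotient bundle on $\P(N_{Z_0/Q_0})$, whose derived direct image is $N_{Z_0/Q_0}$. Thus $R\beta_*T_{X_0}=\Theta$. Conclude by induction on the length of $A$.
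\end{dem}

\begin{lem}\label{LemProd}
Let $Y,P,P'$ be projective families.
\begin{enumerate}
\item Over $A$, every deformation in $Y\times P\times P'$ of a smooth connected subvariety $\Gamma_0\times P_0\times\{t_0\}$ is of the form $\Gamma\times P\times\{t\}$.
\item The arrow $\Hsm(Y)\to\Hsm(Y\times P)$, $\Gamma\mapsto\Gamma\times P$, is an open and closed immersion.
\item Graphs of morphisms $Y\to P$ form an open and closed part of $\Hsm(Y\times P)$.
\end{enumerate}
\end{lem}

\begin{dem}
The global functions on a family over $A$ are the constants. Hence a morphism from it to a scheme factors through $\Spec(A)$, provided it is set-theoretically constant. In (1), apply this first to the projection of the deformation to $P'$. The deformation is flat over $P$ by the fibre criterion; apply it next to the resulting morphism $P\to\Hilb(Y)$.

Openness in (2) follows from (1). Over a trait, the closure of $\Gamma_\eta\times P_\eta$ is $\overline{\Gamma_\eta}\times P$, whence closedness. Openness in (3) is clear. Let $\Gamma$ be a subfamily over a trait, such that $\Gamma_\eta\to Y_\eta$ is an isomorphism. The Jacobian divisor of the birational morphism $\Gamma\to Y$ is supported in $\Gamma_0$. But $\Gamma_0$ is irreducible and dominates $Y_0$, so it is not exceptional. Thus $\Gamma\to Y$ is \'etale, hence an isomorphism.
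\end{dem}

\section{Configurations.}

\begin{defi}
A \emph{configuration} over $S$ consists of finitely many Severi--Brauer schemes $P_i\to S$ of positive dimensions, the \emph{factors}, and finitely many subfamilies $\Gamma_a\subset Y:=\prod P_i$, the \emph{members}. Its \emph{type} records the index sets, the relative dimensions, and a list of conditions $\Gamma_a\subset\Gamma_b$ or $\Gamma_a\cap\Gamma_b=\varnothing$ that are required to hold.
\end{defi}

Configurations of a given type form an algebraic stack $\K$. Indeed, it is locally closed in a product of relative Hilbert schemes over $\prod B\PGL_{n_i+1}$, where $n_i=\dim P_i$. We identify a subfamily of a partial product of factors with its preimage in $Y$.

\begin{defi}
A configuration over a stack $\X$ of finite type over $\Z$ is \emph{universal} if $\X\to\K$ is an open and closed immersion.
\end{defi}

The empty configuration over $\Spec(\Z)$ is universal. By Lemma \ref{LemProd}, each of the following operations turns a universal configuration over $\X$ into one over a new base $\X'\to\X$.
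\begin{itemize}
\item Add a factor. Then $\X'=\X\times B\PGL_{n+1}$.
\item Add a member, ranging over a quasi-compact, open and closed part $\X'$ of $\Hsm(Y/\X)$. It may be required to come from a partial product. It may be a point, a line, a smooth hypersurface of given multidegree, or the graph of a morphism of given multidegree, from a partial product to another factor.
\item Impose an inclusion, or a disjointness condition, between two members.
\end{itemize}
An \emph{expansion} is a sequence of operations for which $\X'\to\X$ is an isomorphism. A \emph{copy} of a factor $P$ is another factor $P'$, with an isomorphism $P\to P'$ whose graph is a member. Adding a copy is an expansion.

\begin{defi}
A subfamily of $P_{i_1}\times\dots\times P_{i_r}$ (repetitions allowed) is \emph{definable} if, after an expansion, its transport to $r$ distinct copies is a member.
\end{defi}

\begin{lem}\label{LemDef}
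Let $\Theta\subset P_{i_1}\times\dots\times P_{i_r}$ be cut out by finitely many conditions $(y_{j_1},\dots,y_{j_s})\in\Gamma$, with $\Gamma$ definable. If $\Theta$ is a subfamily, it is definable. So is a subfamily onto which $\Theta$ projects isomorphically. Members are definable. One may impose an inclusion, or a disjointness condition, between definable subfamilies of the same product, and obtain a universal configuration over the corresponding substack of $\X$.
\end{lem}

\begin{dem}
Suppose that an intersection of members is a subfamily. Add a member of the same dimension, and impose that it lies in each of them. It then equals the intersection, so this is an expansion. Similarly, suppose that a member maps smoothly onto a subfamily $\Theta'$ of a partial product. Add a member coming from this partial product, of the same dimension as $\Theta'$, and impose that it contains the given one. It then equals $\Theta'$.

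Intersecting with graphs of isomorphisms and projecting, one can now transport a member from one set of distinct copies to any other. All assertions follow.
\end{dem}

In particular, graphs of composites of morphisms with definable graphs are definable. So are images of definable points under such morphisms.

\section{Basic stacks as moduli of configurations.}

\subsection{Tensor products.}
A \emph{pointed bundle} is a vector bundle $A$ of rank $\geq2$, with sections $e$ of $A$ and $\eps$ of $A^\vee$, such that $\eps(e)=1$. Duals and tensor products of pointed bundles are pointed. Say that $A$ is \emph{present} in a universal configuration if $\P(A)$ and $\P(A^\vee)$ are factors, and if the points $[e]$, $[\eps]$ and the incidence divisor $D_A\subset\P(A)\times\P(A^\vee)$ are definable. A nowhere vanishing section of $A$ is \emph{definable} if the point it spans is. Its annihilator, a hyperplane in $\P(A^\vee)$, is then definable too.

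A \emph{contraction} on a tensor product of pointed bundles and their duals is a product of forms $\eps(x)$, $\xi(e)$ and $\xi(x)$, in which each variable occurs exactly once. It takes the value $1$ at the base point. We will use the following fact, valid over any base.
\begin{equation}\label{EqDiv}
\parbox{0.85\linewidth}{\emph{A multilinear form vanishing on the divisor of each factor of a contraction is a scalar multiple of that contraction.}}
\end{equation}
Indeed, divide the form by the first factor. The quotient only involves the remaining variables. Evaluating the first variables at base points, one sees that it vanishes on the remaining divisors, and induction applies.

\begin{lem}\label{LemTens}
Consider a universal configuration over $\X$.
\begin{enumerate}
\item One can enlarge it to a universal configuration over $\X\times B\GL_n$, in which $V\oplus\O$ is present, where $V$ is the tautological bundle of rank $n\geq1$.
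\item If $A$ and $B$ are present then, after an expansion, so is $A\otimes B$, and the Segre map $\P(A)\times\P(B)\to\P(A\otimes B)$ has a definable graph. The same holds for the dual Segre map.
\item After an expansion, $\O^2$ is present, pointed by the first basis vector and the first coordinate, and $(1,0)$, $(0,1)$, $(1,1)$ are definable.
\end{enumerate}
\end{lem}

\begin{dem}
(1) Add two factors $P,P'$ of dimension $n$, a smooth hypersurface $D\subset P\times P'$ of bidegree $(1,1)$, and points $o\in P$, $o'\in P'$. Impose that $(o,o')$ is disjoint from $D$. The hypersurface identifies $P'$ with the dual of $P$. The pair $(P,o)$ is uniquely of the form $(\P(A),[e])$, and $o'=[\eps]$ for a unique $\eps$ with $\eps(e)=1$. Finally, $A=\Ker(\eps)\oplus\O$.

(2) Use (1) to add a pointed bundle $C$, of the same rank as $A\otimes B$. Add morphisms of bidegree $(1,1)$
$$\P(A)\times\P(B)\to\P(C),\qquad\P(A^\vee)\times\P(B^\vee)\to\P(C^\vee),$$
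and impose that they preserve base points. They come from unique linear maps $s:A\otimes B\to C$ and $s':A^\vee\otimes B^\vee\to C^\vee$ preserving base points. By Lemma \ref{LemDef}, we may impose that the form $\langle s(a\otimes b),s'(\alpha\otimes\beta)\rangle$ vanishes along $D_A$ and along $D_B$. By \eqref{EqDiv} it equals $\alpha(a)\beta(b)$. Thus $s$ is an isomorphism of pointed bundles, and it determines $s'$. Conversely, every such isomorphism satisfies our conditions. We have therefore performed an expansion.

(3) Add a pointed bundle of rank $2$, and a point disjoint from $[e]$ and from $\P(\Ker\,\eps)$. This point amounts to a trivialisation of $\Ker(\eps)$.
\end{dem}

The next Lemma is a variant of von Staudt's construction of addition.

\begin{lem}\label{LemAdd}
Let $C$ be present, and let $u,v,w$ be definable sections of $C$, on which $\eps$ takes the value $1$. Then $v-u+w$ is definable.
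\end{lem}

\begin{dem}
The line through two everywhere distinct definable points is definable: add a line, and impose that it contains them. So is its intersection with a definable hyperplane that is disjoint from one of the two points. Write sections of $C\otimes\O^2$ as pairs $(x,y)$. By Lemma \ref{LemTens}, the sections $(u,0)$, $(w,0)$, $(v,v)$, $(0,v)$ are definable, and so are the three hyperplanes used below.

The line through $(v,v)$ and $(u,0)$ meets $\eps(x)=0$ at $(v-u,v)$. The line through this point and $(w,0)$ meets $\eps(x)=\eps(y)$ at $(v-u+w,v)$. The line through the latter point and $(0,v)$ meets $\eps(y)=0$ at $(v-u+w,0)$. Take its preimage under the Segre map.
\end{dem}

\subsection{Equations.}
In this subsection, a representation is a representation of the group scheme $G:=\GL_n$, $n\geq1$, on a free $\Z$-module of finite rank. An embedding is an equivariant injection with free cokernel. Let $V$ be the standard representation, and set
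$$A:=V\oplus\Z,\qquad C_r:=(A\otimes A^\vee)^{\otimes r}.$$
These define pointed bundles over $BG$.

\begin{lem}\label{LemEmb}
Every representation $W$ embeds in $\Ker(\eps)\subset C_r$, for all large $r$.
\end{lem}

\begin{dem}
The coaction $W\to W\otimes\Z[G]$ is split by the counit. Hence a twist of $W$ by a power of $\det$ embeds in a sum of copies of $\Z[x_{ij}]_{\leq s}$, for some $s$. This sum is a quotient $C/C'$, where $C$ is a sum of tensor powers of $V$. Let $l$ be the rank of $C'$. As in Chevalley's stabiliser theorem, use the embeddings
$$(C/C')\otimes\Lambda^lC'\hookrightarrow\Lambda^{l+1}C\hookrightarrow C^{\otimes(l+1)}.$$
Here $\Lambda^lC'$ is a power of $\det$. Moreover $\det$, $\det^{-1}$ and $\Z$ embed in $V^{\otimes n}$, $(V^\vee)^{\otimes n}$ and $V\otimes V^\vee$. Thus $W$ embeds in a sum of representations $V^{\otimes i}\otimes(V^\vee)^{\otimes j}$, with $i+j>0$. Each of them is a direct summand of $\Ker(\eps)$, with multiplicity $\binom ri\binom rj$.
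\end{dem}

\begin{prop}\label{PropUniv}
Every basic stack of finite type over $\Z$ carries a universal configuration.
\end{prop}

\begin{dem}
Write the stack as $[U/G]$, with $G=\GL_n$ and $n\geq1$. The $G$-module $\O(U)$ is the union of its finitely generated submodules. So $U$ is open in an affine $G$-scheme $\overline U$ of finite type. The radical ideal of $\overline U-U$ is $G$-stable, since $G$ is smooth. By the resolution property of $BG$, there are representations $W^\vee$ and $W'^\vee$ mapping to $\O(\overline U)$, whose images generate respectively this algebra and this ideal. Then $\overline U$ is closed in $W\times W'$, and $U$ is the locus where the second coordinate is non-zero. By Lemma \ref{LemEmb}, for some $C=C_r$ we may thus view $\overline U$ as a closed $G$-subscheme of
$$\{(f,f')\in C\times C,\ \eps(f)=\eps(f')=1\},$$
in which $U$ is defined by $f'\neq e$.

Both $f$ and $f'$ depend linearly on $f\otimes f'$, and $\eps(f\otimes f')=1$. Hence $\overline U$ is cut out by forms of a common degree $q$ in $f\otimes f'$. Consider the representation consisting of all linear forms on $C^{\otimes2q}$ whose value at $(f\otimes f')^{\otimes q}$ vanishes on $\overline U$. By Lemma \ref{LemEmb} and duality, it is a quotient of some $C'=C_{r'}$. We obtain an invariant linear form $\ell$ on $C'':=C^{\otimes2q}\otimes C'$, such that $\overline U$ is defined, as a scheme, by
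\begin{equation}\label{EqU}
\ell\big((f\otimes f')^{\otimes q}\otimes y\big)=0\quad\text{for all }y\in C'.
\end{equation}
By the first fundamental theorem over $\Z$ \cite[Theorem 3.1]{DP}, invariant multilinear forms on copies of $V$ and $V^\vee$ are spanned by products of pairings. The pairing of $V$, viewed on $A$, is $\xi(x)-\xi(e)\eps(x)$. Hence $\ell=\sum c_\mu\ell_\mu$, where the $\ell_\mu$ are contractions on $C''$, and $c_\mu\in\Z$.

By Lemma \ref{LemTens}, $BG$ carries a universal configuration in which $A$, $C$, $C'$, $C''$ and $C''\otimes\O^2$ are present, with definable Segre maps. Each $\ell_\mu$ is definable. Indeed, add a point of $\P(C''^\vee)$, and impose that its pull-back under the iterated Segre map vanishes on the divisor of each factor of $\ell_\mu$. By \eqref{EqDiv}, this point is $[\ell_\mu]$. So the sections $(\eps,0)$, $(\ell_\mu,0)$ and $(\ell_\mu,-\ell_\mu)$ of $(C''\otimes\O^2)^\vee$ are definable. By Lemma \ref{LemAdd}, so is
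$$(\eps,\ell)=(\eps,0)+\sum c_\mu\big((\ell_\mu,0)-(\ell_\mu,-\ell_\mu)\big).$$
Now add two points $[f],[f']$ of $\P(C)$. Impose that they are disjoint from the hyperplane $\eps=0$, and that $[f']$ is disjoint from $[e]$. Finally, impose that the morphism
$$\P(C')\to\P(C''\otimes\O^2),\qquad y\mapsto\big(0,(f\otimes f')^{\otimes q}\otimes y\big),$$
whose graph is definable, takes values in the annihilator of $(\eps,\ell)$. This is condition \eqref{EqU}. The base is now $[U/G]$.
\end{dem}

\section{A rigid system of faces in $(\P^1)^M$.}\label{SecFaces}

The members of a configuration may intersect in complicated ways. To separate them, we place them over faces of $T:=(\P^1)^M$. The faces must be chosen so that they contribute no moduli, no automorphisms and no degenerations.

Fix a universal configuration over a non-empty stack $\X$. After an expansion and a change of type, we may assume the following.
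\begin{itemize}
\item[(P1)] The factors are grouped in triples, with three members that are graphs of isomorphisms between the three pairs of each triple.
\item[(P2)] Disjointness is only imposed on mutually disjoint pairs of indices, called \emph{twins}. Each twin occurs in exactly one inclusion. It relates it to a non-twin, and two twins of the same pair are related to distinct non-twins.
\end{itemize}
For (P1), add two copies of each factor. For (P2), replace each condition $\Gamma_a\cap\Gamma_b=\varnothing$ by $\Gamma_{a'}\cap\Gamma_{b'}=\varnothing$, where $\Gamma_{a'}\subset\Gamma_a$ and $\Gamma_{b'}\subset\Gamma_b$ are new members of the same dimensions as $\Gamma_a$ and $\Gamma_b$.

\subsection{A coloured graph.}
Let $M\geq3$. We define a graph $\Delta$. Its \emph{ordinary} vertices are the indices of the members. Give them signs, in such a way that twins have opposite signs. The other vertices are the $6M$ \emph{hubs} $h^\pm_{j,c}$, where $c\in\{0,1,\infty\}$, and $j\in\{1,\dots,M\}$ is the \emph{position} of the hub. For a hub $h$, set $\Gamma_h:=Y$. Let $\sigma$ be a cyclic permutation of $\{0,1,\infty\}$, and declare $h^+_{j,c}$ and $h^-_{j,\sigma c}$ to be twins. The edges join:
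\begin{itemize}
\item two distinct ordinary vertices, related by an inclusion in the type;
\item an ordinary vertex and a hub of the same sign;
\item two hubs of the same sign, with distinct positions;
\item $h^+_{j,c}$ and $h^-_{j,c}$.
\end{itemize}
Twins have no common neighbour, and each vertex has at least two neighbours. For an edge $ab$ coming from an inclusion $\Gamma_a\subset\Gamma_b$, set $\Gamma_{ab}:=\Gamma_b$. For other edges, set $\Gamma_{ab}:=Y$. In all cases, $\Gamma_{ab}$ contains $\Gamma_a$ and $\Gamma_b$.

The six paths $h^\pm_{1,c},\dots,h^\pm_{M,c}$ extend to a spanning tree of $\Delta$, by a number of edges independent of $M$. Colour the edges of this tree with $1,\dots,\kappa$, so that adjacent edges have distinct colours, and two adjacent edges have colours used nowhere else. We can take $\kappa$ independent of $M$. Give colour $0$ to all other edges. A colour-preserving automorphism of $\Delta$ fixes a vertex, and hence the whole tree. So it is trivial.

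\subsection{Words.}
A \emph{word} is a map $w:\{1,\dots,M\}\to\{0,1,\infty,*\}$. Its \emph{face} $\Phi(w)\subset T$ is defined by $t_j=w(j)$ whenever $w(j)\neq*$. The dimension of the face is the number $|w|$ of stars. Two words \emph{clash} at $j$ if their letters at $j$ are distinct, and neither is a star. Two faces meet if and only if their words do not clash.

\begin{lem}\label{LemWords}
For $M$ large, there are integers $d,d'$, and words $w_a$, $w_{ab}$ attached to the vertices and edges of $\Delta$, with the following properties.
\begin{enumerate}
\item The word of $h^\pm_{j,c}$ has letter $c$ at $j$. The words of twin hubs of position $j$ clash only at $j$. Those of ordinary twins do not clash. Those of any other two distinct vertices clash.
\item The word $w_{ab}$ clashes neither with $w_a$ nor with $w_b$. It clashes with the words of all other vertices and edges.
\item If $w_{ab}(j)\neq*$, it equals $w_a(j)$ or $w_b(j)$. If $b$ is a hub of position $j$ and $w_a(j)=w_b(j)$, then $w_{ab}(j)\neq*$.
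\item One has $\dim\Gamma_a+|w_a|=d$ and $\dim\Gamma_{ab}+|w_{ab}|=d'+\mathrm{colour}(ab)$. Moreover $\dim Y\leq d\leq d'-2$, and $d'+\kappa+1\leq M/2$.
\end{enumerate}
\end{lem}

\begin{dem}
Label the vertices by distinct binary strings of length $O(\log M)$. Any six labels are distinguished by five of their digits. List all pairs consisting of a set of five digits, and a function of these digits with values in $\{0,1,*\}$. Repeat each entry five times. The list $J$ has $O((\log M)^5)$ entries; identify it with a subset of $\{1,\dots,M\}$. Set $d:=\dim Y+|J|$, and build $w_a$ in four steps.

First, write at each place of $J$ the value of the corresponding function on the label of $a$, and write $0$ elsewhere. Second, wherever two twins clash, replace both letters by stars. Third, in the word of $h^\pm_{j,c}$, write $c$ at place $j$. Fourth, add stars outside $J$, and outside the position of $a$ if it is a hub, until $\dim\Gamma_a+|w_a|=d$.

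Let $p,p'$ be distinct vertices that are not twins, and let $\Sigma$ be a set of at most two other vertices. We claim that
\begin{equation}\label{EqPat}
w_p(j)=0,\quad w_{p'}(j)=1,\quad w_a(j)=*\ \ (a\in\Sigma),\qquad\text{for some }j\in J.
\end{equation}
After the first step, five places have this pattern, and also have stars for the twins of $p$ and $p'$, if any. The second step does not affect the pattern. The third spoils at most four of the five places. This proves the claim, and (1) follows.

Define $w_{ab}(j)$ to be a star if $w_a$ and $w_b$ clash at $j$, or both have a star there. Otherwise, let it be their only letter at $j$ other than a star. Clashes only occur in $J$ and at the positions of $a$ and $b$, so this word has at most $d+|J|+2$ stars. Set $d':=\dim Y+d+|J|+2$. Add stars outside $J$ and these positions, to reach the value required in (4). There is enough room, and (4) holds, because $d'+\kappa=O((\log M)^5)$. Item (3) and the first part of (2) are clear.

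For the second part of (2), use \eqref{EqPat}. Given an edge $ab$ and a third vertex $p'$, take an end $p$ that is not the twin of $p'$, and put the other end in $\Sigma$. Given edges $ab$ and $ab'$, take $p=b$, $p'=b'$ and $\Sigma=\{a\}$; recall that twins have no common neighbour. Given two edges without a common end, choose an end of each so as not to get twins, and put the other two in $\Sigma$.
\end{dem}

\section{Smooth specialisations.}\label{SecSpec}

In this section, $X$ is a projective family of relative dimension $N$, over a trait $\Spec(R)$.

\subsection{Nef values.}

\begin{prop}\label{PropNef}
Let $L$ be an ample $\Q$-divisor on $X$. If $K_X+L$ is nef on $X_\eta$, it is nef on $X_0$.
\end{prop}

\begin{dem}
Suppose not. By Mori's cone theorem \cite[III.1.2]{Ko1}, there is a rational number $\tau>1$ such that $D:=K_X+\tau L$ is nef on $X_0$, and has degree zero on some rational curve. Note that $D$ is ample on $X_\eta$. Choose a non-constant $f:\P^1\to X_0$ of $D$-degree zero, whose $L$-degree is minimal. Since $D$ is nef, $f_*\P^1$ is not numerically equivalent to a non-integral effective cycle of rational curves.

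One has $-K_X\cdot f\geq1$. By \cite[II.1.7]{Ko1}, the scheme $\mathrm{Hom}_R(\P^1,X)$ has dimension at least $-K_X\cdot f+N+1\geq N+2$ at $f$. Near $f$, its generic fibre is empty, since $D$ is ample on $X_\eta$. So $f$ lies on a component $\mathcal H$ of $\mathrm{Hom}(\P^1,X_0)$ of dimension $\geq N+2$. By bend-and-break \cite[Proposition 3.2]{De}, the fibres of
$$\mathcal H\to X_0\times X_0,\qquad g\mapsto(g(0),g(\infty))$$
have dimension $\leq1$ away from the diagonal. The closure $S$ of the image thus has dimension $\geq N+1$.

Let $D_1,D_2$ be the two pull-backs of $D$ to $X_0\times X_0$. We claim that $D_1-D_2$ is numerically trivial on $S$. Limits of our rational curves are integral. Hence each pair of points in $S$ is joined by a rational curve with the same degrees as $f$. A given curve in $S$ is therefore dominated by a curve $B$, along with a rational map $B\times\P^1\dashrightarrow X_0$ and two sections, inducing $B\to S$. On a resolution of this map, $D$ is nef, and has degree zero on the fibres over $B$. By the Hodge index theorem, it is numerically proportional to a fibre. So it has the same degree on both sections, as claimed.

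A multiple of $(D_1-D_2)|_S$ is then algebraically trivial \cite[XIII.4.6]{SGA6}. Consequently, in $\ell$-adic cohomology with $\ell$ invertible in $R$,
$$(D_1-D_2)\cup[S]=0,\qquad\text{where }0\neq[S]\in H^{2j}(X_0\times X_0,\Q_\ell)\text{ and }j\leq N-1.$$
By smooth proper base change and \cite[4.1.1]{Del}, $D$ has the hard Lefschetz property on $H^*(X_0,\Q_\ell)$. So does $-D$. This property passes to tensor products, by the representation theory of $\mathfrak{sl}_2$. Hence cup-product by $D_1-D_2$ is injective in degrees $<2N$, a contradiction.
\end{dem}

\subsection{Extending a morphism to a product of projective spaces.}

\begin{lem}\label{LemMor}
Let $\pi:X_\eta\to\prod\P(V_i)$ be a composite of blow-ups along smooth centres. Let $H_i\in\Pic(X)$ extend the pull-back of $\O_{\P(V_i)}(1)$, and set $H:=\sum H_i$. Assume that $H$ is nef on $X_0$, and that curves in $X_0$ of $H$-degree zero have $H_i$-degree zero, for all $i$. Then there are lattices $\Lambda_i\subset V_i$ such that $\pi$ extends to a morphism $X\to\prod\P(\Lambda_i)$.
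\end{lem}

\begin{dem}
Fix $i$, and let $\pi_i$ be the $i$-th component of $\pi$. For $x\in X(\overline K)$, the line bundle $H_i^{-1}$ on $X$ defines a norm on its fibre at $x$, which is the line $\pi_i(x)\subset V_i\otimes\overline K$.

Let $C\to X_\eta$ be a smooth projective curve with $H\cdot C\leq1$. We may assume that it is geometrically connected and has a rational point, over a finite extension of $K$. Choose a regular projective model $\mathcal C$, mapping to $X$. At most one component of $\mathcal C_0$ has positive $H$-degree, and it has multiplicity one. All the others have $H_i$-degree zero. Recall also Zariski's lemma: a line bundle on $\mathcal C$ that is trivial on $C$, and has degree zero on each component of $\mathcal C_0$, is trivial.

If $\pi_i$ contracts $C$, it follows that $H_i$ is trivial on $\mathcal C$. So the norm is constant along $C$. Each fibre of $\pi_i$ is connected by chains of such curves. Indeed, the fibres of $\pi$ are connected, and lines in the factors lift to $X_\eta$, since $\pi$ is surjective on points with values in any field. Thus the norm only depends on $\pi_i(x)$. We get a function $\|\cdot\|:V_i\to|K|$.

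Let $V'\subset V_i$ be a plane, and let $C\simeq\P^1_K$ lift a line $\P(V')\times\{\mathrm{pt}\}$. Then $H_i$ has degree one on a reduced component of $\mathcal C_0$, and degree zero on the others. By Hensel's lemma, two disjoint sections $p,p'$ of $\mathcal C$ meet this component. By Zariski's lemma, $H_i|_{\mathcal C}\simeq\O(p)\simeq\O(p')$. So $H_i|_{\mathcal C}$ is generated by two sections $s,s'$, and $\|v\|=\max(|s(v)|,|s'(v)|)$ on $V'$.

This holds for every plane, so $\|\cdot\|$ is an ultrametric norm on $V_i$. Since $K$ is complete, its unit ball $\Lambda_i$ is a lattice. An element of $\Lambda_i^\vee$ gives a section of $H_i$ over $X_\eta$, which is integral at every point of $X(R)$. So it has no pole along $X_0$. At each point of $X(R)$, one of these sections is a unit. Hence $\Lambda_i^\vee$ generates $H_i$.
\end{dem}

\subsection{Limits of centres.}
Let $Q$ be a product of projective spaces over $R$, and let $\pi:X\to Q$ be a birational morphism. The exceptional locus of $\pi$ is the support of the Jacobian divisor $K_{X/Q}=\sum\delta_\alpha E_\alpha$. The prime divisors $E_\alpha$ are flat over $R$, because $X_0$ dominates $Q_0$. Set $Z_\alpha:=\pi(E_\alpha)$, and $\delta:=\max\delta_\alpha$.

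\begin{lem}\label{LemCentre}
Assume that $-K_{X/Q}$ is $\pi$-ample, and that $\delta_\alpha\geq N/2$ for all $\alpha$. For each $\alpha$ with $\delta_\alpha=\delta$, assume that $Z_{\alpha,\eta}$ has dimension $d:=N-\delta-1$, and that its preimage is set-theoretically $E_{\alpha,\eta}$. Then these $Z_\alpha$ are smooth over $R$, and pairwise disjoint.
\end{lem}

\begin{dem}
Let $x\in Z_{\alpha,0}$ be a closed point, where $\delta_\alpha=\delta$. Choose a general morphism $\gamma_0:\P^1\to Q_0$, with $\gamma_0(0)=x$, whose components are linear embeddings. The stabiliser of $x$ acts transitively on the points that differ from $x$ in every factor. So $\gamma_0$ meets the set $\bigcup_\beta Z_{\beta,0}$, of codimension $\geq2$, only at $x$. Let $C$ be its lift to $X_0$, and let $\xi\in C$ be the point above $x$.

The tangent direction of $\gamma_0$ is general, so $K_{X/Q}\cdot C$ is the value of the divisorial valuation $\mathrm{ord}_x$ on $K_{X_0/Q_0}$. Consider the rational map $\Bl_xQ_0\dashrightarrow X_0$, which is defined at the generic point of the exceptional divisor. The chain rule bounds this value by the order of the Jacobian of $\Bl_xQ_0\to Q_0$. Thus
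$$\sum\delta_\beta\,(E_\beta\cdot C)\leq N-1.$$
The point $\xi$ is in the exceptional locus, because $\pi^{-1}(x)$ is connected and meets $E_\alpha$. It follows that exactly one $E_\beta$ meets $C$, with $E_\beta\cdot C=1$. In particular, $E_\beta$ is smooth over $R$ at $\xi$.

Let $z\in Z_\alpha(R')$ specialise to $x$, where $R'$ is a finite extension of $R$. Lift $\gamma_0$ to $\gamma:\P^1_{R'}\to Q$, with $\gamma(0)=z$. Resolve the rational map $g:\P^1_{R'}\dashrightarrow X$ lifting $\gamma$. The special fibre maps to a cycle $C+C'$, where $C'$ is effective and contracted by $\pi$. The generic fibre meets $E_\alpha$. Therefore
$$\delta\ \leq\ K_{X/Q}\cdot(C+C')\ =\ \delta_\beta+K_{X/Q}\cdot C'\ \leq\ \delta+K_{X/Q}\cdot C'.$$
By ampleness, $C'=0$. Hence $g$ is a morphism, and $g(0)\in E_\alpha(R')$ is a lift of $z$ that specialises to $\xi$. Such points $z$ exist by flatness, so $\alpha=\beta$. As $\beta$ was defined in terms of $x$ alone, this proves disjointness.

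The Jacobian determinant of $\pi$ vanishes to order $\delta$ at $\xi$. So $d\pi$ has rank $\geq N-\delta$ at $\xi$, and rank $\geq d$ on the tangent space of $E_{\alpha,0}$. Choose a subscheme $\Sigma\subset E_\alpha$ through $\xi$, smooth of relative dimension $d$ over $R$, on which $\pi$ is unramified. Consider
$$\widehat\O_{Z_\alpha,x}\to\widehat\O_{E_\alpha,\xi}\to\widehat\O_{\Sigma,\xi}.$$
The composite is surjective, between rings of dimension $d+1$. Its kernel $\mathfrak p$ is thus a minimal prime. The middle ring is a domain, so $\mathfrak p$ is also the kernel of the first arrow. We have seen that every point $z:\widehat\O_{Z_\alpha,x}\to R'$ factors through the first arrow; hence it kills $\mathfrak p$. These points are dense in the spectrum of $\widehat\O_{Z_\alpha,x}$, which is reduced and flat over $R$. So $\mathfrak p=0$, and $Z_\alpha$ is smooth at $x$.
\end{dem}

\section{Proof of Theorem \ref{Main}.}\label{SecProof}

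Clearly (2) implies (3), and (3) implies (1) by Lemma \ref{LemNec}. Let $\X$ be basic and non-empty. Take a universal configuration over $\X$, by Proposition \ref{PropUniv}, and adopt the notation of Section \ref{SecFaces}.

\subsection{The varieties.}
Set $Q:=Y\times T$, of relative dimension $N$ over $\X$. Define the \emph{vertex centres} and the \emph{edge centres} by
$$Z_a:=\Gamma_a\times\Phi(w_a),\qquad Z_{ab}:=\Gamma_{ab}\times\Phi(w_{ab}).$$
By Lemma \ref{LemWords}, the vertex centres are pairwise disjoint, and so are the edge centres. The centre $Z_{ab}$ meets only $Z_a$ and $Z_b$. The scheme-theoretic intersection
$$W_{a,b}:=Z_a\cap Z_{ab}=\Gamma_a\times\big(\Phi(w_a)\cap\Phi(w_{ab})\big)$$
is a subfamily, of codimension $\geq2$ in $Z_{ab}$.

Let $Q'$ be the blow-up of $Q$ along $\coprod Z_a$. The strict transform $\widetilde Z_{ab}\subset Q'$ is the blow-up of $Z_{ab}$ along $W_{a,b}\sqcup W_{b,a}$. Let $X$ be the blow-up of $Q'$ along $\coprod\widetilde Z_{ab}$, and let $\pi:X\to Q$ be the composite. With the obvious notation for exceptional divisors,
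$$K_{X/Q}=\delta\sum E_a+\sum\delta_{ab}E_{ab},\qquad\delta=N-d-1,\quad\delta_{ab}=N-\dim Z_{ab}-1.$$
By Lemma \ref{LemWords}(4), $\delta>\delta_{ab}\geq N/2$, and every factor of $Q$ has dimension $<N/2$.

The divisor $-K_{X/Q}$ is $\pi$-ample. Indeed, this is local on $Q$, and clear near a point lying on only one centre. Near a point of $W_{a,b}$, choose systems of \'etale coordinates $u,v,w$, so that $Z_a=\{u=w=0\}$ and $Z_{ab}=\{v=w=0\}$. In the charts of $Q'$, one sees that the ideal $(w,u_iv_j)$ pulls back to the product of the ideals of the exceptional divisor and of $\widetilde Z_{ab}$. Thus $-E_a$ and $-E_a-E_{ab}$ are relatively generated, and their sum is relatively ample. Hence so is
$$-K_{X/Q}=(\delta-\delta_{ab})(-E_a)+\delta_{ab}(-E_a-E_{ab}).$$
Let $H_i\in\Pic_{X/\X}(\X)$ be the pull-back of $\O(1)$ from the $i$-th factor of $Q$, and let $H:=\sum H_i$. Since $\X$ is quasi-compact,
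$$\lambda:=-K_X+mH$$
is a polarisation for some large $m>0$. We get a morphism $\Psi:\X\to\M$, and (a) holds.

\subsection{Isomorphisms.}

\begin{prop}\label{PropIso}
Let $x,x'$ be points of $\X$ over an algebraically closed field. Every isomorphism $\varphi:X_x\to X_{x'}$ is induced by a unique isomorphism $x\to x'$.
\end{prop}

\begin{dem}
No vertex centre lies in an edge centre, since each vertex has two neighbours. So the fibre of $\pi$ over a general point of a centre is a projective space of dimension $\geq N/2$. The corresponding exceptional divisor restricts to $\O(-1)$ on it, and the others are disjoint from it. Every morphism from this projective space to $Q_{x'}$ is constant, because the factors of $Q_{x'}$ have smaller dimension. Hence no exceptional divisor occurs in the class $\varphi^*H_i$, which thus comes from $Q_x$. It follows that $\varphi$ descends to a morphism $\psi:Q_x\to Q_{x'}$. By symmetry, $\psi$ is an isomorphism.

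The centres are the images of the exceptional divisors, so $\psi$ maps centres to centres, preserving dimensions and incidences. It induces a colour-preserving automorphism of $\Delta$, which is trivial. Thus $\psi$ respects each $Z_a$.

An isomorphism between products of projective spaces is a product of isomorphisms between factors, up to a permutation. The $j$-th factor of $T$ is the only factor of $Q$ in which the centres of two twin hubs of position $j$ have disjoint images. So $\psi$ preserves this factor. It also preserves the points $0,1,\infty$ on it, which are the images of the centres of these hubs. Therefore $\psi=\psi_Y\times\mathrm{Id}_T$, and $\psi_Y$ respects each member. By (P1), each factor of $Y$ is the only factor involved in both of two graphs that are members. So $\psi_Y$ does not permute the factors, and is an isomorphism of configurations. It induces $\varphi$, and is clearly unique.
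\end{dem}

\subsection{Deformations.}

\begin{prop}\label{PropDefo}
Let $A$ be an Artinian local ring with algebraically closed residue field $F$, and let $x_0\in\X(F)$. Then $x\mapsto X_x$ is an equivalence, from deformations of $x_0$ over $A$ to deformations of the variety $X_{x_0}$.
\end{prop}

\begin{dem}
Since $\X$ is open in $\K$, deformations of $x_0$ are deformations of the configuration. In this proof, a subscript $0$ refers to the objects attached to $x_0$. Apply Lemma \ref{LemBl} twice. A deformation of $X_{x_0}$ is the same as a deformation $(Q,(Z_a))$ of $Q_0$ and its vertex centres, together with deformations $\widetilde Z_{ab}\subset Q':=\Bl_{\coprod Z_a}Q$ of the $\widetilde Z_{ab,0}$. The tangent bundle of $Q_0$ has no higher cohomology, and its sections come from the factors. So $Q$ is canonically a product $Y\times\prod T_j$ of deformations of the factors.

\emph{Blowing down the edges.} By Lemma \ref{LemBl} again, $\widetilde Z_{ab}$ is the blow-up of a deformation $Z_{ab}$ of $Z_{ab,0}$, along deformations $W_{a,b}$ and $W_{b,a}$. The morphism $\widetilde Z_{ab}\to Q$ factors through $Z_{ab}$: it does so topologically, and the direct image of $\O_{\widetilde Z_{ab}}$ is $\O_{Z_{ab}}$. The arrow $Z_{ab}\to Q$ is a closed immersion, as its closed fibre is.

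Consider the exceptional divisor of $\widetilde Z_{ab}$ over $W_{a,b}$, and the trace on $\widetilde Z_{ab}$ of the exceptional divisor of $Q'$ over $Z_a$. These are two flat deformations of the same divisor, whose normal bundle has no sections. They therefore coincide. This gives
\begin{equation}\label{EqInc}
W_{a,b}\subset Z_a\cap Z_{ab}.
\end{equation}

\emph{Recovering the configuration.} By Lemma \ref{LemProd}(1), each of $Z_a$, $Z_{ab}$ and $W_{a,b}$ is the product of a subfamily of $Y$ with a deformed face. Call these subfamilies $\Gamma_a$, $\Gamma_{ab}$ and $\Gamma'$. The deformed face of $Z_a$ is given by points $t_{a,j}\in T_j(A)$, for $w_a(j)\neq*$, and similarly for $Z_{ab}$. By \eqref{EqInc}, $t_{a,j}=t_{ab,j}$ whenever both are defined.

A vertex with letter $c$ at $j$ is either one of the two adjacent hubs $h^\pm_{j,c}$, or a neighbour of one of them. By Lemma \ref{LemWords}(3), all the points $t_{a,j}$ and $t_{ab,j}$ with letter $c$ are thus equal, to a single point $c_j\in T_j(A)$. The three points $0_j,1_j,\infty_j$ trivialise $T_j$ uniquely, and all faces become the standard ones.

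By \eqref{EqInc} we also have $\Gamma'\subset\Gamma_a\cap\Gamma_{ab}$. For dimension reasons $\Gamma'=\Gamma_a$, so $\Gamma_a\subset\Gamma_{ab}$; likewise $\Gamma_b\subset\Gamma_{ab}$. If the edge comes from an inclusion $\Gamma_{a,0}\subset\Gamma_{b,0}$, we get $\Gamma_{ab}=\Gamma_b$, whence $\Gamma_a\subset\Gamma_b$. Otherwise $\Gamma_{ab}=Y$. Disjointness conditions persist. So the $\Gamma_a$ form a deformation $x$ of the configuration, whose centres are the $Z_a$ and $Z_{ab}$.

Finally, $\widetilde Z_{ab}$ is the strict transform of $Z_{ab}$. Indeed, they agree outside the exceptional divisor of $Q'$, which cuts out a Cartier divisor on both. Hence the given deformation is $X_x$.

An isomorphism of deformations $X_x\to X_{x'}$ descends uniquely to $Q$, by Lemma \ref{LemBl}, and respects the factors and the vertex centres. It thus fixes the points $c_j$, and comes from a unique isomorphism of configurations.
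\end{dem}

Geometric fibres of $X$ satisfy $H^1(\O)=H^2(\O)=0$. So $\lambda$ extends uniquely to their deformations, and $\Pic_{X/\X}$ is unramified. An isomorphism $X_x\to X_{x'}$ over $S$ respects $\lambda$ on geometric fibres, by Proposition \ref{PropIso}; hence it does so over $S$. This proves (b). By Propositions \ref{PropIso} and \ref{PropDefo}, and by criterion (O), $\Psi$ is an open immersion.

\subsection{Limits.}

\begin{prop}
The open immersion $\Psi$ is closed.
\end{prop}

\begin{dem}
We use criterion (C). Let $(X,L)$ be a polarised family over a trait, whose generic fibre comes from a point of $\X(K)$. Extending $K$, we may assume that the factors of this configuration are projective spaces. The classes $H_i$ extend to $X$, and $L=-K_X+mH$.

For a small rational number $\theta>0$, the divisors $L\pm\theta H_i$ are ample, and $K_X+L\pm\theta H_i=mH\pm\theta H_i$ are nef on $X_\eta$. By Proposition \ref{PropNef}, they are nef on $X_0$. Hence $H$ is nef on $X_0$, and curves of $H$-degree zero have $H_i$-degree zero. By Lemma \ref{LemMor}, $\pi$ extends to a morphism
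$$\pi:X\to Q=Y\times\prod T_j,$$
where $Y$ is a product of projective spaces over $R$, and the $T_j$ are smooth models of $\P^1_K$. The divisor $-K_{X/Q}=L-mH+\pi^*K_Q$ is $\pi$-ample. Lemma \ref{LemCentre} applies: the closures in $Q$ of the vertex centres are smooth over $R$, and pairwise disjoint.

The closure of $Z_a$ is the product of the closure $\overline\Gamma_a\subset Y$ and the closure of the face. So each $\overline\Gamma_a$ is a subfamily. The words of the twin hubs $h^+_{j,c}$ and $h^-_{j,\sigma c}$ clash only at $j$, and their centres have disjoint closures. Therefore $c$ and $\sigma c$ have distinct specialisations in $T_j$. Thus $T_j=\P^1_R$, with its standard sections $0,1,\infty$. The faces of two ordinary twins $a,b$ meet over the residue field, so $\overline\Gamma_a\cap\overline\Gamma_b=\varnothing$. Inclusions pass to closures. We have obtained an $R$-point $x$ of $\K$. It lies in $\X$, which is closed in $\K$.

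It remains to compare $X$ and $X_x$, by the argument of Matsusaka and Mumford \cite{MM}. They have the same generic fibre. Both map to $Q$, and both maps are isomorphisms over the generic point of $Q_0$. So $X$ and $X_x$ are isomorphic in codimension one. The ample line bundles $L$ and $\lambda$ correspond to each other, and thus have the same section ring. Hence $(X,L)\simeq\Psi(x)$.
\end{dem}

This completes the proof of Theorem \ref{Main}.

\subsection{Proof of the Corollaries.}
The Hilbert polynomial is constant on a connected component of $\M\times\overline\Q$. By Matsusaka's theorem \cite{Ma}, smooth polarised varieties with a given Hilbert polynomial are bounded in characteristic zero. So the component is quasi-compact, and it is basic by the proof of Lemma \ref{LemNec}. Conversely, a connected basic stack of finite type over $\overline\Q$ spreads out to a basic stack $\X$ over a ring $\O_F[1/n]$, where $F$ is a number field. It is a connected component of $\X\times_\Z\overline\Q$. This proves Corollary \ref{CorQ}.

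A quasi-projective scheme over $\Z$ is basic, being the quotient by $\GL_1$ of the frame bundle of an ample line bundle. Together with (b), this gives Corollary \ref{CorRing}.

In Corollary \ref{CorGroup}, let $\mathcal G$ be the classifying stack of the group, or the given gerbe; in the second case put $R:=F$. The stack $\mathcal G$ has the resolution property: by Thomason's theorem in the first case, and because all coherent sheaves are locally free in the second. So $\mathcal G$ is basic. Spreading out, $\mathcal G=\X\times_BR$, where $B\subset R$ is a finitely generated subring, and $\X$ is a basic stack of finite type over $B$. Apply the Theorem to $\X$.

In case (1), the trivial torsor gives a point $x\in\X(R)$, whose automorphism group scheme is the given group. By (b), this is $\AAut(X_x/R)$. In case (2), $\mathcal G$ is the fibre of $\X\times_\Z F$ over a rational point of $\Spec(B\otimes F)$. It is thus a closed substack of $\M\times F$, and is the residual gerbe of its unique point. \hfill$\square$

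\begin{thebibliography}{SGA6}

\bibitem[BP]{BP} I. Bauer, R. Pignatelli, \emph{Rigid but not infinitesimally rigid compact complex manifolds}, Duke Math. J. 170 (2021).

\bibitem[BL]{BL} D. Bragg, M. Lieblich, \emph{Murphy's law for algebraic stacks}, arXiv:2402.00862.

\bibitem[BS]{BS} M. Brion, S. Schr\"oer, \emph{The inverse Galois problem for connected algebraic groups}, arXiv preprint (2022).

\bibitem[De]{De} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext, Springer, 2001.

\bibitem[DP]{DP} C. De Concini, C. Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. 21 (1976).

\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Fl]{Fl} M. Florence, \emph{Realisation of linear algebraic groups as automorphism groups}, arXiv preprint (2023).

\bibitem[Gr]{Gr} P. Gross, \emph{Tensor generators on schemes and stacks}, Algebr. Geom. 4 (2017); arXiv:1306.5418.

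\bibitem[Ho]{Ho} E. Horikawa, \emph{On deformations of holomorphic maps III}, Math. Ann. 222 (1976).

\bibitem[Ko1]{Ko1} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ko2]{Ko2} J. Koll\'ar, \emph{Non-quasi-projective moduli spaces}, Ann. of Math. 164 (2006).

\bibitem[LS]{LS} C. Liedtke, M. Satriano, \emph{On the birational nature of lifting}, Adv. Math. 254 (2014).

\bibitem[Ma]{Ma} T. Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. 94 (1972).

\bibitem[MM]{MM} T. Matsusaka, D. Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. 86 (1964).

\bibitem[Mn]{Mn} N. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988.

\bibitem[SGA6]{SGA6} P. Berthelot, A. Grothendieck, L. Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. 225, Springer, 1971.

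\bibitem[Th]{Th} R. Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. 65 (1987).

\bibitem[To]{To} B. Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. 577 (2004).

\bibitem[Va]{Va} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006).

\bibitem[W1]{W1} J. Wi\'sniewski, \emph{On deformation of nef values}, Duke Math. J. 64 (1991).

\bibitem[W2]{W2} J. Wi\'sniewski, \emph{Rigidity of the Mori cone for Fano manifolds}, Bull. Lond. Math. Soc. 41 (2009).

\end{thebibliography}

\end{document}
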